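\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\PP{\mathbb P^1}
\def\N{\mathrm N}\def\OO{\mathcal O}\def\sF{\mathscr F}
\def\cL{\mathcal L}\def\cE{\mathcal E}\def\cZ{\mathcal Z}\def\cA{\mathcal A}
\def\cP{\mathcal P}\def\cR{\mathcal R}\def\cG{\mathcal G}\def\cC{\mathcal C}
\def\eps{\varepsilon}\def\vp{\varpi}\def\lle{\preccurlyeq}
\def\le{\leqslant}\def\ge{\geqslant}\def\ov{\overline}\def\wt{\widetilde}
\DeclareMathOperator*{\res}{Res}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[Non-vanishing of Cubic Dirichlet $L$-Functions]{Unconditional Non-vanishing of Cubic Dirichlet $L$-Functions over the Eisenstein Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Non-vanishing, mollified moments, cubic characters, large sieve, metaplectic Eisenstein series}

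\begin{abstract}
We show unconditionally that $L(1/2,\chi)\ne0$ for more than $18.4\%$ of the full family of primitive cubic Dirichlet characters over the Eisenstein field, ordered by conductor. A positive proportion was known only under the generalized Riemann hypothesis, and was of size about $\exp(-e^{101})$. For the thin subfamily of square-free moduli, we raise the unconditional proportion from $1/7$ to $2/7$. The main tool is a large sieve inequality in the level aspect for Dirichlet series of cubic Gauss sums.
\end{abstract}
\maketitle

\section{Introduction}
A conjecture of Chowla \cite{Ch} asserts that quadratic Dirichlet $L$-functions never vanish at $s=1/2$. \"Ozl\"uk and Snyder \cite{OS} obtained the proportion $15/16$ under the generalized Riemann hypothesis (GRH), and Soundararajan \cite{So} obtained $7/8$ unconditionally by mollification. For characters of higher order one again expects non-vanishing for almost all characters, but Gauss sums make the moments much harder to compute.

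Let $K=\Q(\omega)$, $\omega=e^{2\pi i/3}$, and let $\chi_c=(\frac{\cdot}{c})_3$ be the cubic residue symbol. We study the family
\begin{equation}\label{family}
\sF=\{\chi_{ab^2}: a,b\equiv1\bmod3,\ ab\ne1\text{ square-free},\ ab^2\equiv1\bmod 9\}.
\end{equation}
The conductor of $\chi_{ab^2}$ is $(ab)$, and $\sF(X)$ denotes the part of $\sF$ with $\N(ab)\le X$.

Most earlier work concerns the thin subfamily $\sF'$ given by $b=1$, which has density zero in $\sF$. Luo \cite{Luo} computed its first moment, and David and G\"ulo\u{g}lu \cite{DG} proved non-vanishing for a proportion $2/13$ under GRH. David, de Faveri, Dunn and Stucky \cite{DFDS} obtained $1/7$ unconditionally. Diaconu, Ion, Pa\c{s}ol and Popa \cite{DIPP} obtained positive proportions for characters of every order. Their work covers cube-free moduli ordered by $\N(ab^2)$, an ordering in which $b$ is typically bounded.

Less is known when $\sF$ is ordered by conductor. Unconditionally, G\"ulo\u{g}lu \cite{Gu} proved non-vanishing on an infinite subset, and de Faveri \cite{dF} recently bounded the second moment by $X^{1+\eps}$. Neither result gives a positive proportion. Under GRH, G\"ulo\u{g}lu and Yesilyurt \cite[Theorem 1.1]{GY} obtained the proportion $3(\sqrt3-1)^{-2}\exp(-e^{101.3})$. We remove the hypothesis and improve the constant.

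\begin{thm}\label{main}
Unconditionally,
\[
\liminf_{X\to\infty}\frac{\#\{\chi\in\sF(X):L(1/2,\chi)\ne0\}}{\#\sF(X)}\ge\frac67-2\log\frac75=0.18419\ldots
\]
For the subfamily $\sF'$, the corresponding lower limit is at least $2/7$.
\end{thm}

\subsection{Statement of Results}
Let $\gamma(c)$ be the normalized cubic Gauss sum. Given a sequence $x=(x_l)$ supported on square-free $l\equiv1\bmod3$, and $0\ne h\in\Z[\omega]$, put
\[
F_x(h,s)=\sum_{l,m\equiv1\bmod3}x_l\,\gamma(lm)\ov{\chi}_{lm}(h)\N(m)^{-s}.
\]
Our first result is proved in Section \ref{sec:LS}.

\begin{thm}\label{LS}
Let $x$ be supported on $\N(l)\le Y$. Then $(s-\frac56)F_x(h,s)$ is holomorphic in $\Re s>1/2$, with polynomial growth in closed vertical strips. For $H,Y\ge1$, $u\equiv1\bmod3$, $0<\eps<1/10$ and $\Re s=1/2+\eps$,
\[
\sum_{0<\N(h)\le H}|F_x(hu^3,s)|^2\ll_\eps|s|^{O_\eps(1)}(HY\N(u))^{O(\eps)}\bigl(H+H^{1/2}Y^{5/4}\bigr)\sum_l|x_l|^2.
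\]
\end{thm}

The Lindel\"of bound for each $l$ separately would give only $HY$ in place of the bracket. The saving comes from an analogue over $K$ of Young's large sieve for rationals \cite{Yo}.

Now fix $0<\delta<1/10$ and a smooth $W\ge0$ with compact support in $(0,1)$. For a function $\phi$ of the pairs in \eqref{family}, and $B\ge1/2$, put
\[
\langle\phi\rangle=\sum_{B<\N(b)\le2B}\ \sum_aW(\N(ab)/X)\phi(a,b).
\]
Write $\cL=(1-3^{-1/2})L(1/2,\chi_{ab^2})$, and let $M$ be the mollifier of length $Y$ defined in Section \ref{sec:moll}.

\begin{thm}\label{moments}
Suppose that $X$ is large in terms of $\delta$ and $W$, and that
\begin{equation}\label{range}
X^\delta\le Y\le X^{-\delta}\min(X^{2/5},X^{1/2}/B).
\end{equation}
Then, with absolute implied constants,
\[
\langle\cL M\rangle=(1+O(\delta))\langle1\rangle,\qquad
\langle|\cL M|^2\rangle\le(1+O(\delta))\Bigl(1+\frac{\log X}{\log Y}\Bigr)\langle1\rangle.
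\]
\end{thm}

This is proved in Section \ref{sec:mom}. We apply Poisson summation in $a$, as in \cite{DFDS}, and merge the dual variable with $b$, as de Faveri does in \cite{dF}. Theorem \ref{LS} then applies. The pole at $5/6$ is controlled by perturbing the M\"obius function in the mollifier and by comparing three sizes of the family. The square-free sieve is handled by positivity, which is why we obtain only an upper bound for the second moment.

Theorem \ref{moments} says nothing when $\N(a)\asymp\N(b)$. It nevertheless implies Theorem \ref{main}, because $\log\N(b)/\log X$ is equidistributed in $[0,1]$ over $\sF(X)$. The conjectured proportion $1$ remains open. If $Y^{5/4}$ could be replaced by $Y$ in Theorem \ref{LS}, our argument would give $1-2\log\frac32=0.18906\ldots$ for $\sF$ and $1/3$ for $\sF'$. We have not been able to prove that bound.

\section{Preliminaries}
\subsection{Notation}
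Put $\OO=\Z[\omega]$, $\mathbf e(z)=e^{2\pi i(z+\bar z)}$ and $c_K=2\pi/\sqrt3$. An element is \emph{primary} if it is $\equiv1\bmod3$. Unless stated otherwise, elements of $\OO$ are primary, except that $h,k$ are arbitrary and non-zero. The letter $\vp$ denotes a primary prime. We put $\psi(q)=\#\PP(\OO/q)=\N q\prod_{\mathfrak p\mid q}(1+1/\N\mathfrak p)$ and $\wt W(s)=\int_0^\infty W(y)y^{s-1}dy$.

We write $U\lle V$ if $U\ll_\eps T^{O(\eps)}V$ for all small $\eps>0$. Here $T$ is the product of the size parameters in Section \ref{sec:LS}, and $T=X$ in Section \ref{sec:mom}. The constant $C$ may depend on $\eps$ and $\delta$. A quantity is \emph{negligible} if it is $O(T^{-A})$ for every $A$. Among elements of norm $T^{O(1)}$, each has $\lle1$ divisors, and $\lle1$ of them have a given radical.

\subsection{Cubic Characters and Gauss Sums}
We use the following standard facts \cite{IR,HBP}. For primary $m,n$ we have $\chi_m(n)=\chi_n(m)$ and $m^3\equiv1\bmod9$. So the last condition in \eqref{family} says that $a\equiv b\bmod9$. The nine characters of the group of primary classes modulo $9$ are $c\mapsto\chi_c(t)$, with $t\in\mathcal T=\{\omega^i(\sqrt{-3})^j:0\le i,j\le2\}$.

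Put $\gamma(h,c)=\N c^{-1/2}\sum_{d\bmod c}\chi_c(d)\mathbf e(hd/c)$ and $\gamma(c)=\gamma(1,c)$. Then $|\gamma(c)|=\mu^2(c)$, and $\gamma(h,c)=\ov\chi_c(h)\gamma(c)$ if $(h,c)=1$. Moreover,
\begin{equation}\label{mult}
\gamma(h,c_1c_2)=\gamma(h,c_1)\gamma(hc_1,c_2),\qquad\gamma(c_1c_2)=\gamma(c_1)\gamma(c_2)\ov\chi_{c_2}(c_1),
\end{equation}
the first for coprime $c_1,c_2$ and the second for all $c_1,c_2$. If $\vp\nmid h$, $p=\N\vp$ and $i\ge1$, then
\begin{equation}\label{local}
\gamma(h\vp^j,\vp^i)=\begin{cases}
(1-1/p)p^{i/2}&i\le j,\ i\equiv0\bmod3,\\
-p^{(j-1)/2}&i=j+1\equiv0\bmod 3,\\
p^{j/2}\gamma(h,\vp)&i=j+1\equiv1\bmod 3,\\
p^{j/2}\ov{\gamma(h,\vp)}&i=j+1\equiv2\bmod 3,
\end{cases}
\end{equation}
and the sum vanishes in the remaining cases.

\subsection{Hecke $L$-functions}\label{sec:L}
We need imprimitive characters too. Let $b$ be square-free and let $a\equiv b\bmod9$ be arbitrary. Write
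\begin{equation}\label{fact}
e=(a,b),\qquad b=eb_1,\qquad a=ea_1a_2^2a_3^3,\qquad u=ea_3,
\end{equation}
with $a_1a_2$ square-free. The character $m\mapsto\chi_m(ab^2)$ is induced by the primitive Hecke character $\chi^*=\chi_{a_1}\ov\chi_{a_2b_1}$, whose conductor has norm $\cC=\N(a_1a_2b_1)$. We have
\[
\cL(s):=\sum_m\frac{\chi_m(ab^2)}{\N m^s}=(1-3^{-s})\cE(s)L(s,\chi^*),\qquad\cE(s)=\prod_{\vp\mid u}\Bigl(1-\frac{\chi^*(\vp)}{\N\vp^s}\Bigr).
\]
Put $\cL_2(s)=\cL(s)\ov{\cL(\bar s)}$, $\cE_2(s)=\cE(s)\ov{\cE(\bar s)}$ and
\[
G(s)=e^{s^2}(1-4s^2)^2c_K^{-2s}\Bigl(\frac{\Gamma(\frac12+s)(1-3^{-1/2})}{\Gamma(\frac12)(1-3^{-1/2-s})}\Bigr)^2.
\]
By Hecke's functional equation, $\cC^sG(s)\cL_2(\frac12+s)/\cE_2(\frac12+s)$ is entire and even. This includes the case where $\chi^*$ is principal.

\subsection{The Size of the Family}
Let $b$ be square-free. By M\"obius inversion, the number of $a\equiv b\bmod9$ with $\N a\le A$ and $ab$ square-free is $\varrho(b)A+O(A^{1/2+\eps}\N b^\eps)$, where $\varrho(b)=\varrho(1)\N b/\psi(b)>0$. Also $\sum_{\N b\le B}\mu^2(b)\varrho(b)\sim c_0B$ for some $c_0>0$. The hyperbola method and partial summation give
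\begin{equation}\label{size}
\#\sF(X)\sim c_0X\log X,\qquad\langle1\rangle=(1+o(1))\wt W(1)X\sum_{B<\N b\le2B}\frac{\mu^2(b)\varrho(b)}{\N b},
\end{equation}
uniformly for $B\le X^{1/2}$. In particular, $\langle1\rangle\gg X$ unless it is zero.

\section{Definition of the Mollifier}\label{sec:moll}
We need a power saving in certain sums of the mollifier coefficients. We obtain it by changing the M\"obius function slightly at the primes.

\begin{lem}\label{pseudo}
There is a completely multiplicative $f$ with $0\le f(\vp)\le2$ and
\[
\sum_\vp|f(\vp)-1|\frac{\log\N\vp}{\N\vp}\le\delta
\]
such that $\cP(s)=\prod_\vp(1-f(\vp)\N\vp^{-s})$ continues holomorphically to $\Re s>2/3$, and $\cP(s)\ll e^{C|s|}$ for $\Re s\ge2/3+\eps$.
\end{lem}
\begin{proof}
For $y\asymp x^{2/3}$, the sum of $\log p$ over primes $p\equiv1\bmod3$ in $(x,x+y]$ is $y/2+O(y/\log^3x)$; see \cite{PPS}. Put $f(\vp)=1$ if $\N\vp\le n_0^3$. For each integer $n\ge n_0$, take $f$ constant on the primes with $n^3<\N\vp\le(n+1)^3$, so that the sum of $f(\vp)\log\N\vp$ over them is $(n+1)^3-n^3$. Then $f(\vp)-1\ll(\log\N\vp)^{-3}$, which gives the two inequalities if $n_0$ is large.

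By construction, $\sum_{\N\vp\le x}f(\vp)\log\N\vp=x+O(x^{2/3})$. Hence $\cP'/\cP(s)-1/(s-1)$ is holomorphic and $O(|s|)$ for $\Re s\ge2/3+\eps$. Now integrate horizontally from $\Re s=2$.
\end{proof}

For all primary $a,b$ we define
\begin{equation}\label{moll}
M(a,b)=\sum_l\frac{\lambda(l)\chi_l(ab^2)}{\N l^{1/2}},\qquad
\lambda(l)=\frac{\mu(l)f(l)}{2\pi i\log Y}\int_{(\eps)}\Bigl(\frac Y{\N l}\Bigr)^ze^{z^2}\frac{dz}{z^2}.
\end{equation}
Thus $\lambda(l)\ll_A(Y\N l)^\eps(1+\N l/Y)^{-A}$. We also use the cutoff
\[
V_0(y)=\frac1{2\pi i}\int_{(\eps)}y^{-s}e^{s^2}\frac{ds}s,
\]
which is both $1+O(y^A)$ and $O(y^{-A})$ for every $A>0$.

\section{Upper Bound for Sums of Gauss Sums}\label{sec:LS}
We state two propositions, deduce Theorem \ref{LS} from them, and then give their proofs.

For $0\ne q\in\OO$, not necessarily primary, call a function $\Phi$ on $\PP(\OO/q)$ \emph{primitive} if it sums to zero over every fibre of the reduction to $\PP(\OO/d)$, for every proper divisor $d$ of $q$. Let $\|\Phi\|^2$ be the mean of $|\Phi|^2$. The orthogonal projection onto the primitive functions has kernel $K_q(\det(x,y))$, where
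\begin{equation}\label{kernel}
K_q(n)=\sum_{d\mid(q,n)}\mu(q/d)\psi(d),\qquad1_{q\mid n}=\frac1{\psi(q)}\sum_{r\mid q}K_r(n).
\end{equation}
Moduli and divisors are taken up to units.

We represent points of $\PP(K)$ by column vectors with coprime entries in $\OO$. Given $g\in\mathrm{SL}_2(\C)$, the \emph{height} of $x$ is $\|gx\|^4$. Distinct points satisfy
\begin{equation}\label{det}
1\le\N\det(x,y)=\|gx\|^2\|gy\|^2\sin^2\angle(gx,gy).
\end{equation}
So at most one point has height less than $1$, and $O(1+H)$ points have height at most $H$. Let $\Delta(Q,H)$ be the least number such that
\[
\sum_{\|gx\|^4\le H}\Bigl|\sum_{\N q\le Q}\Phi_q(x)\Bigr|^2\le\Delta(Q,H)\sum_{\N q\le Q}\|\Phi_q\|^2
\]
for all $g$ and all primitive $\Phi_q$ modulo $q$. It is non-decreasing in $Q$ and $H$.

\begin{prop}\label{P1}
For $Q,H\ge1$ we have $\Delta(Q,H)\lle Q^2+H$.
\end{prop}

For square-free $l$, put $U_l(h,s)=\sum_{c:\,l\mid c}\gamma(h,c)\N c^{-s}$. Write $\|x\|^2=\sum|x_l|^2$.

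\begin{prop}\label{Eis}
The series $U_l(h,s)$ continues holomorphically to $\Re s>1/2$, except for at most a simple pole at $5/6$. The residue has the form $\cR(h)/\psi(l)$, with $\sum_{\N h\le H}|\cR(h)|^2\lle H^{2/3}$. For $1/2+\eps\le\Re s\le2$,
\[
\sum_{\N h\le H}\Bigl|(s-\tfrac56)\sum_{\N l\le Y}x_l\N l^sU_l(h,s)\Bigr|^2\lle|s|^CY^{2\Re s-1}(H+Y^2)\|x\|^2.
\]
\end{prop}

\subsection{Proof of Theorem \ref{LS}}
For $n$ square-free and coprime to $l$, let $U_l^n$ be the series $U_l$ restricted to $(c,n)=1$. We first remove this restriction, in the manner of Heath-Brown and Patterson \cite{HBP}.

Let $\vp\nmid lnh_0$. Put $p=\N\vp$, $y=p^{1/2-s}$, $w=y^3$ and $T_j=U_l^{n\vp}(h_0\vp^j,s)$, which depends only on $j$ modulo $3$. For $i\in\{0,1\}$ put $P_i=1+i(1-1/p)w$. By \eqref{mult} and \eqref{local},
\begin{align*}
U_l^n(h_0\vp^{3i},s)&=P_iT_0+p^{-1/2}\gamma(h_0,\vp)w^iy\,T_1,\\
U_l^n(h_0\vp^{3i+1},s)&=P_iT_1+p^{-1/2}\ov{\gamma(h_0,\vp)}w^iy^2\,T_0,\\
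U_l^n(h_0\vp^{3i+2},s)&=(1-w/p)(1+w)^i\,T_2.
\end{align*}
The first two equations have determinant $(1-w/p)(1+(2-1/p)w+w^2)^i$. The quadratic has its roots on $|w|=1$. So for $\Re s\ge1/2+\eps$ we can solve for the $T_j$, with diagonal coefficients $O_\eps(1)$ and off-diagonal coefficients $O_\eps(p^{-1/2})$.

Now let $n$ be the product of the primary primes dividing $hu$, so that
\[
F_x(hu^3,s)=\sum_{(l,n)=1}x_l\N l^sU_l^n(h,s).
\]
Form $h^\flat$ from $h$ by reducing modulo $3$ into $\{3,4,5\}$ every exponent of a primary prime that exceeds $5$. This does not change $U^n_l$, and $h\mapsto h^\flat$ has fibres of size $\lle1$. Removing the primes of $n$ one at a time gives
\[
U_l^n(h,s)=\sum_{d_1d_2\mid n,\ d_2\mid h}A(h,d_1,d_2,s)\,U_l(h^\flat d_1/d_2,s),\qquad A\lle\N(d_1d_2)^{-1/2},
\]
where $A$ is holomorphic in $\Re s>1/2$ and independent of $l$. The continuation and growth of $F_x$ follow from Proposition \ref{Eis}.

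From now on take $\Re s=1/2+\eps$ and omit powers of $|s|$. Detect $(l,n)=1$ by $\sum_{j\mid(l,n)}\mu(j)$, and apply Cauchy--Schwarz over the $\lle1$ triples $(j,d_1,d_2)$. Suppose that $\N d_1\asymp D$. The element $h'=h^\flat d_1/d_2$ has norm $O(HD)$ and is divisible by $d_1$, so each pair $(h',d_2)$ arises $\lle1$ times. Since $\sum1/\N d_2\lle1$, Proposition \ref{Eis} gives
\begin{equation}\label{LS0}
\sum_{\N h\le H}|F_x(hu^3,s)|^2\lle\max_{D\ge1}\frac{HD+Y^2}D\sum_j\sum_{l:\,j\mid l}|x_l|^2\lle(H+Y^2)\|x\|^2.
\end{equation}
For later use, the same argument shows that
\begin{equation}\label{residue}
\res_{s=5/6}F_x(hu^3,s)=\cR_u(h)\sum_{(l,hu)=1}\frac{x_l\N l^{5/6}}{\psi(l)},\qquad\sum_{\N h\le H}|\cR_u(h)|^2\lle H^{2/3}.
\end{equation}

We improve \eqref{LS0} for small $H$ in two ways. Let $F_1$ be the series with $x_l=1_{l=1}$. By \eqref{mult}, $F_x(h,s)=\sum_lx_l\gamma(l)\ov\chi_l(h)F_1(hl,s)$. Cauchy--Schwarz and \eqref{LS0} for $F_1$ therefore bound our sum by $HY\|x\|^2$.

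Next, put $x^\vp_l=x_{\vp l}$. Separating the terms with $\vp\mid m$ or $\vp\mid l$ gives
\[
|F_x(h,s)|\le|F_x(h\vp^3,s)|+|F_x(h\vp,s)|+|F_{x^\vp}(h\vp,s)|.
\]
Square this, average over $P\le\N\vp\le2P$, and sum over $h$. In the first two terms we treat $h\vp^3$ and $h\vp$ as single variables. In the third we use $\sum_\vp\|x^\vp\|^2\lle\|x\|^2$. By \eqref{LS0}, our sum is $\lle P^{-1}(HP^3+Y^2)\|x\|^2$. The choice $P=4+(Y^2/H)^{1/3}$ gives $(H+H^{1/3}Y^{4/3})\|x\|^2$. The theorem follows, because
\[
\min(HY,H^{1/3}Y^{4/3})\le(HY)^{1/4}(H^{1/3}Y^{4/3})^{3/4}=H^{1/2}Y^{5/4}.
\]

\subsection{Eisenstein Series: Proof of Proposition \ref{Eis}}
Let $\Gamma$ be the principal congruence subgroup of level $3$ in $\mathrm{SL}_2(\OO)$. Its set $\mathcal X$ of first rows consists of the coprime pairs $(c,d)\equiv(1,0)\bmod3$. Put $\kappa(c,d)=\chi_c(d)$. Kubota's theorem \cite{Ku,Pa}, after transposition, says that $\kappa$ of the first row is a character of $\Gamma$. Thus $\kappa(x\tau)=\kappa(x)\kappa(\tau)$ for $x\in\mathcal X$ and $\tau\in\Gamma$.

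We represent $(z,v)\in\mathbb H=\mathrm{SL}_2(\C)/\mathrm{SU}_2$ by $g=v^{-1/2}\left(\begin{smallmatrix}v&z\\0&1\end{smallmatrix}\right)$ and use the measure $dz\,dv/v^3$. Let $\varphi$ be one of
\[
\varphi_1(y)=1_{y\le1},\qquad\varphi_2(y)=(7y-4)1_{y\le1},
\]
whose Mellin transforms are $1/s$ and $(3s-4)/(s^2+s)$. For primary square-free $q$ and $T>0$, put
\[
E_q(g,t;T)=\sum_{x\in\mathcal X}\kappa(x)K_q(xt)\varphi(\|xg\|^2/T),\qquad t\in\PP(\OO/q).
\]
This is bounded in $g$ and primitive in $t$, and
\begin{equation}\label{aut}
E_q(\tau g,t;T)=\ov\kappa(\tau)E_q(g,\tau^{-1}t;T)\qquad(\tau\in\Gamma).
\end{equation}

\subsubsection{The norm of $E_q$}
The mean of $K_q(xt)K_q(yt)$ over $t$ is $K_q(\det(x,y))$. Open the square and unfold the sum over $y$ to $y=(1,0)$. In lower triangular coordinates, $\|yg\|^2=1/v$ and $\|(c,d)g\|^2=(|dv|^2+|dz+c|^2)/v$. The term $d=0$ gives a multiple of $\psi(q)T^2$. For $d\ne0$, unfold the $z$-integral to $\C$ and use $\int_\C(v^2+|z|^2)^{-s}dz=\pi v^{2-2s}/(s-1)$. With constants $c_1,c_2$, we obtain
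\begin{equation}\label{norm}
\int_{\Gamma\backslash\mathbb H}\|E_q(g,\cdot\,;T)\|^2=c_1\psi(q)T^2+c_2\int_{(2)}\wt\varphi(s)^2D_q(s)T^{2s}\frac{ds}{s-1},
\end{equation}
where
\[
D_q(s)=\sum_{0\ne d\in3\OO}\frac{K_q(d)}{\N d^s}\sum_{\substack{c\bmod3d\\c\equiv1\bmod3}}\chi_c(d).
\]
The inner sum runs over a group, so it vanishes unless $d$ is a cube. Summing over cubes gives
\[
D_q(s)=\frac{2\cdot3^{3-3s}}{1-3^{2-3s}}\,\frac{\zeta_K(3s-3)}{\zeta_K(3s-2)}\prod_{\vp\mid q}\frac{\N\vp^{4-3s}-1}{1-\N\vp^{2-3s}}.
\]
In $\Re s>1$ the only possible pole is at $4/3$, and it is absent when $q\ne1$. On $\Re s=1+\eps/2$, the convexity bound gives $D_q(s)\lle|s|\N q$. Hence
\begin{equation}\label{norm2}
\eqref{norm}\lle\N q\,(T^2+T^{2+\eps})\qquad\text{if $q\ne1$ or $\varphi=\varphi_2$},
\end{equation}
uniformly in $T$. In the remaining case it is $O(T^2+T^{8/3})$.

\subsubsection{Restriction to a strip}
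Let $0<v_0\le1$, $\mathcal S=(\C/3\OO)\times[v_0,2v_0]$ and $t_0=\binom10$. Given coefficients $y_q$, put $E(g;T)=\sum_{\N q\le Y}y_qE_q(g,t_0;T)$. Fold $\mathcal S$ into $\Gamma\backslash\mathbb H$. The cosets $\tau\in\Gamma_\infty\backslash\Gamma$ give distinct points $t=\tau^{-1}t_0$, and $\|g^{-1}t\|^2=1/v(\tau g)$. By \eqref{aut},
\begin{align}
\int_{\mathcal S}|E(g;T)|^2&\le\int_{\Gamma\backslash\mathbb H}\ \sum_{\|g^{-1}t\|^4\le v_0^{-2}}\Bigl|\sum_qy_qE_q(g,t;T)\Bigr|^2\notag\\
&\le\Delta(Y,v_0^{-2})\sum_q|y_q|^2\int_{\Gamma\backslash\mathbb H}\|E_q(g,\cdot\,;T)\|^2.\label{strip}
\end{align}
On $\mathcal S$ we have $\|xg\|^2\ge v_0$ for all $x\in\mathcal X$. So for $\Re s>2$,
\begin{equation}\label{mellinE}
\mathbf E(s):=\sum_qy_q\sum_{x=(c,d)}\frac{\kappa(x)K_q(c)}{\|xg\|^{2s}}=\frac1{\wt\varphi(s)}\int_{v_0}^\infty E(g;T)T^{-s}\frac{dT}T.
\end{equation}
Take $\varphi=\varphi_2$, and use \eqref{norm2}, \eqref{strip}, Proposition \ref{P1} and Minkowski's inequality. They show that $(s-\frac43)\mathbf E(s)$ is a holomorphic $L^2(\mathcal S)$-valued function in $\Re s>1$, and that for $\Re s\ge1+\eps$,
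\begin{equation}\label{Ebound}
\int_{\mathcal S}|(s-\tfrac43)\mathbf E(s)|^2\lle|s|^4v_0^{2-2\Re s}(Y^2+v_0^{-2})\sum_q\N q\,|y_q|^2.
\end{equation}
If $y_1=0$, the choice $\varphi=\varphi_1$ shows that $\mathbf E(s)$ has no pole. If $y_q=1_{q=1}$, the same choice with $s\downarrow4/3$ shows that the residue has squared norm $\lle v_0^{-2}$.

\subsubsection{Fourier coefficients}
The characters of $\C/3\OO$ are $\mathbf e(\nu z)$, with $3\sqrt{-3}\,\nu\in\OO$. Since $3\sqrt{-3}$ is a cube, unfolding the sum over $d$ shows that the coefficient of $\mathbf E(s)$ at $\nu=h/(3\sqrt{-3})$ is a constant times
\[
v^{2-s}J(\nu v,s)\sum_qy_q\Psi_q(h,s),\qquad\Psi_q(h,s)=\sum_cK_q(c)\gamma(h,c)\N c^{1/2-s}.
\]
Here, uniformly for $\Re s\ge1+\eps$,
\[
J(\xi,s)=\int_\C\frac{\mathbf e(-\xi z)\,dz}{(1+|z|^2)^s}=\frac\pi{s-1}+O_\eps(|\xi|^\eps).
\]
So $|J(\nu v,s)|\gg1/|s|$ on $\mathcal S$ for $\N h\le H$, provided $v_0\le c_\eps|s|^{-1/\eps}H^{-1/2}$ with $c_\eps$ small. This continues $\Psi_q$ to $\Re s>1$, with a possible pole only when $q=1$. Taking $v_0$ equal to this bound, Parseval's identity and \eqref{Ebound} give
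\[
\sum_{\N h\le H}\Bigl|(s-\tfrac43)\sum_qy_q\Psi_q(h,s)\Bigr|^2\lle|s|^C(H+Y^2)\sum_q\N q\,|y_q|^2
\]
for $1+\eps\le\Re s\le5/2$. For the residue $\cR(h)$ of $\Psi_1$, we get $v_0^{-2/3}\sum|\cR(h)|^2\lle v_0^{-2}$, as claimed.

Finally, \eqref{kernel} gives $U_l(h,s)=\psi(l)^{-1}\sum_{q\mid l}\Psi_q(h,s+\frac12)$. We take $y_q=\sum_{l:\,q\mid l}x_l\N l^s/\psi(l)$. By Cauchy--Schwarz, $\sum\N q|y_q|^2\lle Y^{2\Re s-1}\|x\|^2$, and Proposition \ref{Eis} follows.

\subsection{The Projective Line: Proof of Proposition \ref{P1}}
We follow the scheme of Young \cite{Yo}, which builds on Heath-Brown \cite{HB}: divisor switching alternates with Poisson summation, and in each step two large main terms cancel. Allowing every $g$ keeps the induction short. In this subsection elements of $\OO$ need not be primary. For $1\le\beta\le2$, consider the statements
\[
(A_\beta)\quad\Delta(Q,H)\lle H+Q^{2\beta},\qquad\qquad(B_\beta)\quad\Delta(Q,H)\lle Q^2+H^\beta.
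\]
The iterates of $\beta\mapsto\beta'=2-1/\beta$ starting at $2$ tend to $1$. So the next two lemmas prove the proposition.

\begin{lem}
The statement $(B_2)$ holds, and $(A_\beta)$ implies $(B_{\beta'})$.
\end{lem}
\begin{proof}
By duality we must bound $\sum_{\N r\le Q}\sum_{x,y}\alpha_x\ov\alpha_yK_r(\det(x,y))$ for $\|\alpha\|=1$. Each $r$ contributes a non-negative amount. A single point contributes $O(Q^2)$, so we may assume that $\alpha$ is supported on heights $\asymp H_0$, all in $[1,H]$.

Fix a smooth $W\ge0$, compactly supported in $(1,\infty)$, with $W\ge1$ on $[2,6]$. Put
\[
w_r=\sum_{q:\,r\mid q}\frac{\N q}{\psi(q)}W\Bigl(\frac{\N q}Q\Bigr),\qquad
w_r'(\nu)=\sum_{d:\,r\mid d}\frac\nu{\N d\,\psi(d)}W\Bigl(\frac\nu{Q\N d}\Bigr).
\]
Then $w_r\ge0$, and $w_r\gg Q^{-\eps}$ for $\N r\le Q$. Also $w_r'(\nu)=0$ for $\nu\le Q\N r$. Expand $\sum_{q\mid n}\N q\,W(\N q/Q)$ by \eqref{kernel}, both directly and, when $n\ne0$, after writing $q=n/d$. For $\N n\le H$ this gives
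\begin{equation}\label{switch}
\sum_{\N r>H/Q}w_rK_r(n)=O(Q^2)1_{n=0}+\sum_{\N r\le H/Q}\bigl(w_r'(\N n)-w_r\bigr)K_r(n).
\end{equation}
If $Q>H$ the last sum is empty, so $\Delta(Q,H)\lle Q^2$. Monotonicity gives $(B_2)$.

Now let $H^{1/2}\le Q\le H$. The series
\[
Z_r(s)=\sum_{q:\,r\mid q}\frac{\N q^{1-s}}{\psi(q)}=\frac{\N r^{1-s}}{\psi(r)}\zeta_K(s)\prod_{\mathfrak p\nmid r}\Bigl(1-\frac{\N\mathfrak p^{-s}}{\N\mathfrak p+1}\Bigr)
\]
has a residue $c_r\ll1/\N r$ at $s=1$, and
\[
w_r=\int_{(2)}\wt W(s)Z_r(s)Q^s\frac{ds}{2\pi i},\qquad
w'_r(\nu)=\frac{Q^2}\nu\int_{(2)}\wt W(2-s)Z_r(s)\Bigl(\frac\nu Q\Bigr)^s\frac{ds}{2\pi i}.
\]
Move both contours to $\Re s=\eps$. Both residues equal $c_rQ\wt W(1)$, so $w_r'(\nu)-w_r=f_r(\nu)+O(Q^\eps)$, where $f_r=w'_r-c_rQ\wt W(1)$ and the $O$-term is independent of $\nu$. The function $f_r$ is constant for $\nu\le Q\N r$. Hence
\[
f_r^{(j)}(\nu)\lle Q^2(\nu+Q\N r)^{-1-j}\qquad(0\le\nu\ll H).
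\]
The $O$-terms, and the moduli omitted on the left of \eqref{switch}, contribute $\lle\Delta(H/Q,H)$.

For $\N r\asymp R$, split $f_r$ smoothly into pieces $(Q^2/H_1)f_{r,H_1}(\nu/H_1)$, with $H_1$ dyadic and $QR\ll H_1\ll H$. Here $f_{r,H_1}$ is supported in $[0,2]$ and has derivatives $\lle1$. Partition $\PP(\C)$ into regular cells of diameter about $\rho=\min(1,H_1/H_0)^{1/2}$. By \eqref{det}, each cell interacts with $O(1)$ cells.

For an interacting pair of cells, rotate and then apply $\mathrm{diag}(\rho^{1/2},\rho^{-1/2})$. This replaces $g$ by some $g'$ for which all points involved have height $O(H_1)$. The weight is now a smooth function of the bounded variables $H_1^{-1/4}g'x$ and $H_1^{-1/4}g'y$. Fourier inversion separates them, uniformly in $r$. So the piece contributes $\lle(Q^2/H_1)\Delta(O(R),O(H_1))$.

By $(A_\beta)$ and $R\ll H/Q\le Q$, we conclude that
\[
\Delta(Q,H)\lle Q^2+Q(H/Q)^{2\beta-1}\qquad(Q^2\ge H).
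\]
Replacing $Q^2$ by $Q^2+H^{\beta'}$ gives $(B_{\beta'})$.
\end{proof}

\begin{lem}
The statement $(B_\beta)$ implies $(A_{\beta'})$.
\end{lem}
\begin{proof}
Let $H=R^2\ge Q^2$. We may assume that $Q/2<\N q\le Q$ and $\sum\|\Phi_q\|^2=1$. We may also assume that $\|gx\|^2\ge1/R$ for all $x$, since otherwise only one point is counted. Call $x$ \emph{low} if $\|gx\|^2\le y_0=H^\eps Q^2/R$. The low points contribute at most $\Delta(Q,y_0^2)$.

For $t\in\PP(\OO/q)$, let $\Lambda_t=\{\mathbf v\in\OO^2:q\mid\det(\mathbf v,t)\}$. Extend $\Phi_q$ to $\OO^2$ as $\sum_t\Phi_q(t)1_{\Lambda_t}$. By primitivity,
\begin{equation}\label{hom}
\Phi_q(ex)=1_{(e,q)=1}\Phi_q(x)\qquad(x\in\PP(K),\ e\in\OO).
\end{equation}
For an $\OO$-lattice $\Lambda\subset\OO^2$ of index $n$, Poisson summation reads
\[
\sum_{\mathbf v\in\Lambda}e^{-c_K\|g\mathbf v\|^2/R}=\frac{R^2}n\sum_{\mathbf v\in\Lambda}e^{-c_KR\|g\mathbf v\|^2/n}.
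\]
We group the vectors by lines. Let $y_x=\|g\mathbf v\|^2$ for a generator $\mathbf v$ of $\Lambda\cap Kx$, and put
\[
\vartheta(y)=\sum_{0\ne k\in\OO}e^{-c_Ky\N k}-\frac1y=\int_{(\sigma)}6\Gamma(s)\zeta_K(s)(c_Ky)^{-s}\frac{ds}{2\pi i}\qquad(0<\sigma<1).
\]
Each low line has the same main term $R/y_x$ on both sides, and the other lines are negligible on the right. Thus, up to a negligible error,
\begin{equation}\label{lines}
\sum_{x\text{ not low}}\ \sum_{0\ne\mathbf v\in\Lambda\cap Kx}e^{-c_K\|g\mathbf v\|^2/R}=\frac{R^2}n-1+\sum_{x\text{ low}}\Bigl(\frac{R^2}n\vartheta\Bigl(\frac{Ry_x}n\Bigr)-\vartheta\Bigl(\frac{y_x}R\Bigr)\Bigr).
\end{equation}

Take $\Lambda=\Lambda_{t_1}\cap\Lambda_{t_2}$, multiply by $\Phi_{q_1}(t_1)\ov{\Phi_{q_2}(t_2)}$, and sum over all $q_i,t_i$. The left side becomes a weighted sum of $|\sum_q\Phi_q(\mathbf v)|^2$. Up to a constant, it majorizes the contribution of the points that are not low. We have $n=\N(q_1q_2/d)$, where $d$ is the largest divisor of $(q_1,q_2)$ with $t_1\equiv t_2\bmod d$. Write $\N d^{1-s}=\sum_{k\mid d}\phi_s(k)$, so that $\phi_s(k)\lle\N k^{1-\Re s}$ for $\Re s\le1$.

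The term $-1$ contributes a non-positive amount. The term $R^2/n$ contributes
\[
R^2\sum_k\phi_0(k)\sum_{t\in\PP(\OO/k)}\Bigl|\sum_{q:\,k\mid q}\frac1{\N q}\sum_{t_1\equiv t\bmod k}\Phi_q(t_1)\Bigr|^2\le R^2,
\]
since only $q=k$ survives and $\phi_0(k)\psi(k)\le\N k^2$.

For $k\mid q$ and $t\in\PP(\OO/k)$, put $\Phi_q^t=\sum_{t_1\equiv t\bmod k}\Phi_q(t_1)1_{\Lambda_{t_1}}$. Each $\Lambda_{t_1}$ here is a sublattice of $\Lambda_t\cong\OO^2$ with quotient $\OO/(q/k)$. For a prime $\mathfrak p\mid q/k$, two of them agree modulo $q/(k\mathfrak p)$ in $\Lambda_t$ exactly when the $t_1$ agree modulo $q/\mathfrak p$. Hence $\Phi_q^t$ is the extension to $\Lambda_t$ of a primitive function modulo $q/k$, and
\[
\sum_t\|\Phi_q^t\|^2=\frac{\psi(q)}{\psi(q/k)}\|\Phi_q\|^2\lle\N k\,\|\Phi_q\|^2.
\]
Let $ex$ generate $\Lambda_t\cap Kx$, so that $e\mid k$. For $\Re s>1$, the quantity $6\zeta_K(s)y_x^{-s}$ is the sum of $\|g\mathbf v\|^{-2s}$ over $0\ne\mathbf v\in\Lambda\cap Kx$. By \eqref{hom} for $\Phi^t_q$ and analytic continuation, the first $\vartheta$-term in \eqref{lines} contributes the integral, against $6\Gamma(s)\zeta_K(s)c_K^{-s}$, of
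\begin{equation}\label{dualP}
R^{2-s}\sum_{k,t}\phi_s(k)\sum_{x\text{ low}}\ \sum_{q_1,q_2\equiv0\bmod k}\frac{\Phi_{q_1}^t(ex)\ov{\Phi_{q_2}^t(ex)}}{\N(q_1q_2)^{1-s}\|g(ex)\|^{2s}}\prod_{\mathfrak p\mid q_1q_2/k^2}(1-\N\mathfrak p^{-s}).
\end{equation}
The last product is the product of those for $q_1/k$ and $q_2/k$, times
\[
\sum_{j\mid(q_1/k,\,q_2/k)}\mu^2(j)\prod_{\mathfrak p\mid j}(\N\mathfrak p^s-1)^{-1}.
\]
So for $\sigma\ge\eps$, separating $q_1$ from $q_2$ costs a factor $\lle1$.

Fix $k,t,e$ and a dyadic range $\|gx\|^2\asymp y\ll y_0$. By primitivity, $\Phi_q^t(ex)=0$ unless $(e,q/k)=1$. In that case multiplication by $e$ maps $\Lambda'=\Lambda_{t\bmod k/e}$ into $\Lambda_t$, and is an isomorphism modulo $q/k$. Thus $\Phi_q^t(ex)$ is a primitive function of $x\in\Lambda'$, with the same norm. After rescaling $\Lambda'$ to the covolume of $\OO^2$, our points have height $\asymp y^2\N e/\N k$.

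Choose $\sigma=\eps$ or $\sigma=1-\eps$, whichever is better, and apply $(B_\beta)$. After summing over $t$, the contribution is $\sum_{q:\,k\mid q}\|\Phi_q\|^2$ times
\[
\lle\min\Bigl(\frac{R^2\N k}{Q^2},\frac R{y\N e}\Bigr)\,\N k\,\Bigl(\frac{Q^2}{\N k^2}+\Bigl(\frac{y^2\N e}{\N k}\Bigr)^\beta\Bigr)\le R^2+Ry^{2\beta-1}.
\]
The sums over $k,e,y$ cost a factor $\lle1$. The second $\vartheta$-term has the shape \eqref{dualP} with only $k=1$, and with $R^s$ in place of $R^{2-s}\N(q_1q_2)^{s-1}$. On $\sigma=\eps$ it is $\lle\Delta(Q,y_0^2)$. Altogether,
\[
\Delta(Q,H)\lle H+Q^{4\beta-2}H^{1-\beta}\qquad(H\ge Q^2).
\]
Replacing $H$ by $H+Q^{2\beta'}$ gives $(A_{\beta'})$.
\end{proof}

\section{First and Second Mollified Moments}\label{sec:mom}
Assume \eqref{range}. Put $Z=X^\eta$, where $\eta$ is a small absolute multiple of $\delta$, and let $\eps$ be small in terms of $\eta$. All parameters below are $X^{O(1)}$. A \emph{pair} is a pair $(a,b)$ as in Section \ref{sec:L} with $B<\N b\le2B$.

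\subsection{Approximate Functional Equations}
Let $V(y)=\frac1{2\pi i}\int_{(2)}G(s)y^{-s}\frac{ds}s$. For every pair, put
\[
I_1=\sum_m\frac{\chi_m(ab^2)}{\N m^{1/2}}V\Bigl(\frac{\N m}{Z\N(ab)}\Bigr),\qquad
I_2=2\sum_{m_1,m_2}\frac{\chi_{m_1}\ov\chi_{m_2}(ab^2)}{\N(m_1m_2)^{1/2}}V\Bigl(\frac{\N(m_1m_2)}{\N(ab)}\Bigr).
\]
Note that $I_2$ is real. Moving the contour to $\Re s=-2$ and using the functional equation gives
\begin{equation}\label{afe}
I_2=2|\cL(\tfrac12)|^2-I_2',\qquad
I_2'=\frac1{\pi i}\int_{(2)}\cL_2(\tfrac12+s)\frac{\cE_2(\frac12-s)}{\cE_2(\frac12+s)}\Bigl(\frac{\cC^2}{\N(ab)}\Bigr)^sG(s)\frac{ds}s.
\end{equation}
If $ab\ne1$ is square-free, then $I_2'=I_2$. For $I_1$ we move to $\Re s=-1/2+\eps$ and use the convexity bound. So on $\sF(X)$,
\begin{equation}\label{afe2}
I_1-\cL(\tfrac12)\lle Z^{-1/2},\qquad I_2=|\cL(\tfrac12)|^2.
\end{equation}
With $M_1=M$ and $M_2=|M|^2$, we shall evaluate the sums over all pairs
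\[
S_j(X')=\sum_{a,b}\upsilon(a,b)W\Bigl(\frac{\N(ab)}{X'}\Bigr)I_jM_j,\qquad\upsilon(a,b)=\Bigl(\sum_{d^2\mid ab,\ \N d\le Z}\mu(d)\Bigr)^2.
\]

\subsection{Poisson Summation}\label{sec:Poisson}
All our averages have the shape
\begin{equation}\label{shape}
\sum_b\ \sum_{\substack{a\equiv b\bmod9\\v\mid a}}\ \sum_{l_1,l_2,m_1,m_2}\frac{\lambda(l_1)\lambda(l_2)}{\N(c_1c_2)^{1/2}}\,\chi_{c_1}\ov\chi_{c_2}(ab^2u^3)\,\Omega(\N a),\qquad c_i=l_im_i.
\end{equation}
Here $b$ runs over some set of elements of norm $O(B_0)$. The smooth weight $\Omega$ depends on $b,m_1,m_2$ and varies on scales $\gg A_0$. The terms are negligible unless $\N(c_1c_2)\lle N_0$. For the first moment, $l_2$ and $m_2$ are absent.

Write $c_i=r_in_i$, where $n_1n_2$ is the product of the primes dividing $c_1c_2$ exactly once. Then $r=r_1r_2$ is powerful, and we may assume that $(r,buv)=1$. For $j=0,1,2$, let $e_j$ be the product of the primes $\vp\mid r$ whose exponent in $r_1/r_2$ is $j$ modulo $3$. With $q_i=e_in_i$, we have
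\[
\chi_{c_1}\ov\chi_{c_2}(a)=\chi_{q_1}\ov\chi_{q_2}(a)\sum_{e\mid(e_0,a)}\mu(e).
\]
By cubic reciprocity, the primitive character $\chi_{q_1}\ov\chi_{q_2}$ has normalized Gauss sum $\gamma(q_1)\ov{\gamma(q_2)}$. Apply Poisson summation to $a/(ve)$ modulo $9q_1q_2$.

The zero frequency survives only if $c_1c_2^2$ is a cube, and we call its total the \emph{diagonal}. A frequency $k\ne0$ contributes to the sum over $a$ the amount
\begin{multline*}
\xi\,\mu(e)\,\gamma(q_1)\ov{\gamma(q_2)}\,\ov\chi_{q_1}\chi_{q_2}(kbv^2e^2u^3)\\
\times\int_{(-1)}\wt\Omega(w)\,c_K^{2w-1}\frac{\Gamma(1-w)}{\Gamma(w)}\frac{\N(q_1q_2)^{1/2-w}}{\N(9ve)^w\N k^{1-w}}\frac{dw}{2\pi i},
\end{multline*}
where $|\xi|=1$, and $\xi$ depends on $q_1,q_2$ only modulo $9$. With negligible error, we restrict to $\N r\le X^{O(1)}$ and
\begin{equation}\label{krange}
\N k\lle\frac{\N(vee_1e_2)N_0}{A_0\N r}.
\end{equation}

We now separate the variables. Remove the condition $(n_1,n_2)=1$ by M\"obius inversion, writing $n_i=dn_i'$ with $(d,r)=1$; again only $\N d\le X^{O(1)}$ matters. Factor $\gamma(q_i)$ by \eqref{mult}, and expand $\xi$ in the characters $\ov\chi_{n_1'}(t_1)\chi_{n_2'}(t_2)$ with $t_i\in\mathcal T$. The arithmetic dependence on $n_i'$, including all square-free and coprimality conditions, is then $\gamma(n_i')\ov\chi_{n_i'}(h_i)$, conjugated when $i=2$. Here
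\[
h_i=t_ikbv^2e^2e_id\,(ue'e_{3-i})^3,\qquad e'=e_0/e.
\]
Write $l_i=l_i^0l_i'$ and $m_i=m_i^0m_i'$, with $l_i^0m_i^0=r_id$ and $l_i'm_i'=n_i'$. There are $\lle1$ choices of $l_i^0,m_i^0$. Insert the factor $V_0(\N l_i'/X^\eps Y)$ at negligible cost, and then insert \eqref{moll} with variable $z_i$. The sum over $l_i',m_i'$ becomes the series $F_x(h_i,w)$, with a smooth weight in $m_i'$ coming from $\Omega$, and with
\begin{equation}\label{x}
x_l=\mu(l)f(l)\N l^{-z_i-w}V_0(\N l/X^\eps Y).
\end{equation}
For $i=2$ it is $\ov{F_{\bar x}(h_2,\bar w)}$, which is treated identically.

The sequence $x$ is independent of $b,k,r,e,d$. On $\Re w=1/2$ we have $\|x\|\lle1$, and its rapidly decaying tail beyond $X^{2\eps}Y$ is negligible, by applying Theorem \ref{LS} to dyadic blocks. On this line the remaining arithmetic factors are $O(\N(rek)^{-1/2}\N d^{-1})$. We sum them as follows.

\begin{lem}\label{sum}
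Let $\Theta(H)$ be non-decreasing, with $H^{-1/2}\Theta(H)$ non-increasing. Suppose that $\cG_1,\cG_2\ge0$ satisfy $\sum_{\N h\le H}\cG_i(hn^3)^2\lle H^{1/2}\Theta(H)$ for all $H,\N n\le X^{O(1)}$. Then, subject to \eqref{krange},
\[
\sum_{b,k,r_1,r_2,e,d}\frac{\cG_1(h_1)\cG_2(h_2)}{\N(rek)^{1/2}\N d}\lle\N v^{O(1)}B_0^{1/2}\,\Theta(B_0N_0/A_0).
\]
\end{lem}
\begin{proof}
We omit powers of $\N v$. Restrict the norms of $k,d,e,e',e_1,e_2$ to dyadic ranges $K_0,D,E,E',E_1,E_2$. Given $e_0,e_1,e_2$, there are $\lle1$ choices of $r_1,r_2$, and $\N r\gg(EE'E_1E_2)^2$. By \eqref{krange},
\[
H_i:=K_0B_0E^2E_iD\lle ED\cdot B_0N_0/A_0.
\]
Fix $e',e_{3-i}$ and treat $t_ikbv^2e^2e_id$ as one variable. This gives
\[
\sum\cG_i(h_i)^2\lle E'E_{3-i}H_i^{1/2}(ED)^{1/2}\Theta(B_0N_0/A_0).
\]
By Cauchy--Schwarz, the block contributes $\lle\Theta(B_0N_0/A_0)$ times
\[
\frac{E'(E_1E_2)^{1/2}(H_1H_2)^{1/4}(ED)^{1/2}}{EE'E_1E_2(EK_0)^{1/2}D}=\frac{B_0^{1/2}}{(E_1E_2)^{1/4}}.\qedhere
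\]
\end{proof}

\subsection{Preliminary Upper Bounds}
For smooth $\phi$ supported in $[1/2,2]$, put $D_L(a,b)=\sum_m\chi_m(ab^2)\N m^{-1/2}\phi(\N m/L)$.

\begin{lem}\label{crude}
For $A_0,B_0,L\gg1$ and any $u$, with polynomial dependence on finitely many derivatives of $\phi$,
\[
\sum_{\substack{\N a\le A_0,\ \N b\le B_0\\a\equiv b\bmod9}}|(D_LM)(au^3,b)|^2\lle A_0B_0+B_0LY+(A_0B_0)^{1/2}Y^{5/4}+(A_0B_0^2Y)^{1/3}L.
\]
\end{lem}
\begin{proof}
It suffices to treat $\N a\asymp A_0$, and we majorize this range by a multiple of $\exp(-\log^2(\N a/A_0))$. We obtain \eqref{shape} with $v=1$ and $N_0=L^2Y^2$. The diagonal is $\lle A_0B_0$.

For $k\ne0$, move $w$ to $\Re w=1/2$. The Mellin transform of the majorant is $\sqrt\pi A_0^we^{w^2/4}$, and the sum over $l_i',m_i'$ is
\[
\int_{(2)}\wt\phi(s)(L/\N m_i^0)^sF_x(h_i,s+w)\frac{ds}{2\pi i}.
\]
Moving to $\Re s=\eps$ shows that this is $\lle\cG_i(h_i)$, where
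\[
\cG_i(h)=\int_{(\eps)}|\wt\phi(s)F_x(h,s+w)\,ds|+L^{1/3}\bigl|\res_{s=5/6}F_x(h,s)\bigr|.
\]

Insert \eqref{x} in \eqref{residue} and open $V_0$. The sum over $l$ becomes an integral, with Gaussian decay, of Euler products
\[
\prod_{\vp\nmid n}\Bigl(1-\frac{f(\vp)\N\vp^{-s}}{1+1/\N\vp}\Bigr),\qquad\N n\le X^{O(1)}.
\]
Each is $\cP(s)$ times a function that is holomorphic and $\lle1$ for $\Re s\ge2/3$. By Lemma \ref{pseudo} we may take $\Re s=2/3+2\eps$, which corresponds to the line $\Re=\eps$ in $V_0$. So the sum over $l$ is $\lle e^{C(|z_i|+|w|)}$. This growth is absorbed by $e^{z_i^2+w^2/4}$.

By Theorem \ref{LS} and \eqref{residue}, Lemma \ref{sum} applies with $\Theta(H)=H^{1/2}+Y^{5/4}+H^{1/6}L^{2/3}$. The resulting bound $(A_0B_0)^{1/2}\Theta(B_0L^2Y^2/A_0)$ is the sum of the last three terms in the lemma.
\end{proof}

\begin{lem}\label{crude2}
For $X/Z^2\le X'\le X$, summing over pairs and in the notation \eqref{fact},
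\begin{gather}
\sum_{\N(ab)\le X'}(1+|I_1|^2+|I_2|)|M|^2\lle X',\label{cr1}\\
\sum_{\N(ab)\le X,\ \N(ea_2a_3)>Z}|I_2'||M|^2\lle XZ^{-1/2}.\label{cr2}
\end{gather}
\end{lem}
\begin{proof}
If $\chi^*$ is principal, then $a/b$ is a cube. There are $O((XB)^{1/3})$ such pairs. For them $I_1,I_2,I_2'\lle1$, because $G$ has a double zero at $1/2$, and $|M|^2\lle Y$. They contribute $\lle X^{5/6}$, and we discard them.

For $L\lle X^{1/2}$, Lemma \ref{crude} and \eqref{range} give $\sum|D_LM|^2\lle X'+X^{1-\delta/3}\ll X'$. The case $L=1$ bounds $\sum|M|^2$. The balanced approximate functional equation \cite[Theorem 5.3]{IK} for $\chi^*$ bounds $\cL(\frac12+\eps+it)$ by rapidly convergent Mellin integrals of polynomials $D_L$ with $L\lle X^{1/2}(1+|t|)^2$. In doing so we keep the factors $\cE(s)^{\pm1}$ and $(1-3^{-s})^{\pm1}$, which are $\lle1$ for $\Re s\ge1/4$, inside the integrals. Hence
\begin{equation}\label{cr3}
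\sum_{\N(ab)\le X'}|\cL(\tfrac12+\eps+it)M|^2\lle(1+|t|)^CX'.
\end{equation}
Moving the contours in $I_1$ and $I_2$ to $\Re s=\eps$ proves \eqref{cr1}. By Mellin inversion, \eqref{cr3} also gives $\sum|D_LM|^2\lle X$ for every $L\le X^{O(1)}$.

For \eqref{cr2}, restrict the norms of $e,a_2,a_3$ to dyadic ranges $E,A_2,A_3$. Expand $\cL_2$ in \eqref{afe} and split it smoothly into products of two polynomials, of lengths $L_1\ge L_2$. For $\Re s>0$ we have $\cE_2(\frac12-s)\lle\N u^{2\Re s}$. So a product is negligible unless
\[
L_1L_2\lle\frac{\cC^2\N u^2}{\N(ab)}\ll\frac X{(EA_2A_3^2)^2}.
\]
For the remaining products take $\Re s=\eps$.

For each $e,a_3$, apply Lemma \ref{crude} to the variables $a_1$ and $a_2b_1$, with $u=ea_3$, $A_0\asymp X/(BEA_2^2A_3^3)$ and $B_0\asymp BA_2/E$. Summing over the $O(EA_3)$ choices of $e,a_3$ gives
\[
\sum|D_{L_2}M|^2\lle\frac X{EA_2A_3^2}+X^{1/2}\bigl(BY+Y^{5/4}+(XBY)^{1/3}\bigr)\ll\frac XZ.
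\]
Since $\sum|D_{L_1}M|^2\lle X$, Cauchy--Schwarz gives \eqref{cr2}.
\end{proof}

\subsection{Estimate of the Off-diagonal Terms}
Put
\[
W^*(y)=W(y)-2Z^{5/6}W(Zy)+Z^{5/3}W(Z^2y),\qquad\wt{W^*}(s)=(1-Z^{5/6-s})^2\wt W(s).
\]
By \eqref{cr1}, $S_j(X')\lle X'$. So replacing $W$ by $W^*$ changes $S_j(X)$ by $\lle XZ^{-1/6}$. Trivially, it changes the diagonal by $\lle XZ^{-1/6}$ as well.

Open $\upsilon$. Since $b$ is square-free, $d^2\mid ab$ means that $v=d^2/(d,b)$ divides $a$. The sum with $W^*$ is therefore a combination of $Z^{O(1)}$ sums \eqref{shape}, with $u=1$, $\N v\le Z^4$, $A_0=X/(BZ^2)$, $B_0=B$ and $N_0=XY^2$. For $j=2$,
\[
\wt\Omega(w)=\frac{\N b^{-w}}{\pi i}\int_{(3)}\frac{X^{s+w}}{\N(m_1m_2)^s}\wt{W^*}(s+w)G(s)\frac{ds}s.
\]
So the sums over $l_i',m_i'$ give two series $F_x$, both evaluated at $s+w$. Their double pole at $s+w=5/6$ is cancelled by the double zero of $\wt{W^*}$. We may therefore move to $\Re w=1/2$, and then to $\Re s=\eps$, without meeting a pole.

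By Theorem \ref{LS}, Lemma \ref{sum} applies with $\Theta(H)=H^{1/2}+Y^{5/4}$. The terms with $k\ne0$ contribute
\[
\lle Z^{O(1)}X^{1/2}(BY+Y^{5/4})\ll Z^{O(1)}X^{1-\delta}\ll X/Z,
\]
provided $\eta/\delta$ is small. The case $j=1$ is the same, with an extra factor $Z^s$, a single series $F_x$, and $\cG_2=1$.

\subsection{The Main Terms}
The diagonal involves the mean value of $\upsilon(a,b)\chi_{c_1}\ov\chi_{c_2}(ab^2)$ over $a$. Replacing $\upsilon(a,b)$ by $\mu^2(ab)$ changes this mean by
\[
\ll\sum_{\N d>Z}\N d^{\eps-2}\,\N((d,b))\lle1/Z.
\]
Let $\mathbb X_\vp$ be independent random variables, with $\mathbb X_\vp=0$ for $\vp\mid b$. For $\vp\nmid b$, let $\mathbb X_\vp$ be $0$ with probability $1/(\N\vp+1)$, and otherwise a uniformly chosen cube root of unity. We obtain
\begin{equation}\label{Sj}
S_j(X)=\sum_{B<\N b\le2B}\frac{\mu^2(b)\varrho(b)}{\N b}\int_0^\infty W(y/X)J_j(y)\,dy+O(X^{1+O(\eps)}Z^{-1/6}),
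\end{equation}
where
\begin{align*}
J_1(y)&=\frac1{(2\pi i)^2\log Y}\iint\cZ_1(s,z)(Zy)^sG(s)Y^ze^{z^2}\frac{ds\,dz}{sz^2},\\
J_2(y)&=\frac2{(2\pi i)^3\log^2Y}\iiint\cZ_2(s,z_1,z_2)y^sG(s)Y^{z_1+z_2}e^{z_1^2+z_2^2}\frac{ds\,dz_1dz_2}{sz_1^2z_2^2}.
\end{align*}
All contours lie to the right of $0$ and, with $p=\N\vp$,
\begin{align*}
\cZ_1&=\prod_\vp\mathbb E\,\frac{1-f(\vp)\mathbb X_\vp p^{-1/2-z}}{1-\mathbb X_\vp p^{-1/2-s}},\\
\cZ_2&=\prod_\vp\mathbb E\,\frac{(1-f(\vp)\mathbb X_\vp p^{-1/2-z_1})(1-f(\vp)\ov{\mathbb X}_\vp p^{-1/2-z_2})}{(1-\mathbb X_\vp p^{-1/2-s})(1-\ov{\mathbb X}_\vp p^{-1/2-s})}.
\end{align*}
At the origin, every local factor is $1+O(|f(\vp)-1|/p)$.

The product $\cZ_1$ converges absolutely for $\Re s,\Re z\ge-1/10$, uniformly in $b$. Shifting both contours there gives
\begin{equation}\label{J1}
J_1(y)=1+O(\delta)+o(1)\qquad(y\asymp X).
\end{equation}

For $J_2$, take $\Re z_i=1/\log X$. For $\Re s\ge-1/10$, the function $\cZ_2$ equals $\zeta_K(1+2s)\cP(1+s+z_1)\cP(1+s+z_2)$ times an Euler product with factors
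\[
1+f(\vp)^2p^{-1-z_1-z_2}+O(p^{-6/5}+1_{\vp\mid b}\,p^{-4/5}).
\]
This product is $\lle1$. By Lemma \ref{pseudo}, the line $\Re s=-1/10$ contributes $\lle X^{-1/10}$, and only the residue at $s=0$ remains. Write
\[
\cZ_2=\frac{(s+z_1)(s+z_2)}{2s(z_1+z_2)}\,\cA(s,z_1,z_2).
\]
When all real parts lie in $[0,1/10]$, the function $\cZ_2$ equals
\[
\frac{\zeta_K(1+2s)\zeta_K(1+z_1+z_2)}{\zeta_K(1+s+z_1)\zeta_K(1+s+z_2)}
\]
times an Euler product with factors $1+O(|f(\vp)-1|/p+p^{-3/2}+1_{\vp\mid b}/p)$. Differentiating a factor multiplies this $O$-term by $\log p$. So in that region $\cA$ and its first derivatives are $\ll(\log\log X)^C(1+|s|+|z_1|+|z_2|)^C$, and $\cA(0,0,0)=1+O(\delta)$.

The residue of $2\cZ_2y^sG(s)/s$ at $s=0$ is
\[
\cA(0,z_1,z_2)\Bigl(1+\frac{z_1z_2\log y}{z_1+z_2}\Bigr)+\frac{z_1z_2}{z_1+z_2}\,\partial_s(\cA G)\big|_{s=0}.
\]
Estimating absolutely, we may drop the second term and replace $\cA(0,z_1,z_2)$ by $\cA(0,0,0)$. The resulting error in $J_2$ is $O((\log\log X)^C/\log X)$. Finally, $\int Y^ze^{z^2}z^{-2}\frac{dz}{2\pi i}=\log Y+O(1)$ and
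\[
\frac1{(2\pi i)^2}\iint\frac{Y^{z_1+z_2}e^{z_1^2+z_2^2}}{z_1z_2(z_1+z_2)}\,dz_1dz_2=\int_1^\infty V_0(t/Y)^2\frac{dt}t=\log Y+O(1).
\]
Therefore, uniformly in $b$,
\begin{equation}\label{J2}
J_2(y)=(1+O(\delta))\Bigl(1+\frac{\log X}{\log Y}\Bigr)+o(1)\qquad(y\asymp X).
\end{equation}

\subsection{Proof of Theorem \ref{moments}}
We have $0\le\upsilon\lle1$, and $\upsilon=1$ on $\sF$. Suppose that $ab$ is not square-free and $\upsilon(a,b)\ne0$. Then the largest square-free $d$ with $d^2\mid ab$ has $\N d>Z$, and it divides $ea_2a_3$. There are $\lle X/Z$ such pairs with $\N(ab)\le X$.

By Cauchy--Schwarz and \eqref{cr1}, these pairs contribute $\lle XZ^{-1/2}$ to $S_1(X)$. In $S_2(X)$ we use the inequality $I_2\ge-|I_2'|$ from \eqref{afe}, together with \eqref{cr2}. In view of \eqref{afe2} and \eqref{cr1}, we obtain
\[
\langle\cL M\rangle=S_1(X)+O(X^{1+O(\eps)}Z^{-1/2}),\qquad\langle|\cL M|^2\rangle\le S_2(X)+O(X^{1+O(\eps)}Z^{-1/2}).
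\]
The theorem now follows from \eqref{Sj}, \eqref{J1}, \eqref{J2} and \eqref{size}.

\subsection{Proof of Theorem \ref{main}}
Choose $0\le W\le1$ with $\wt W(1)\ge1-\delta$. Let $B=X^t$ run over the powers of $2$ in $[1/2,X^{1/2-2\delta}]$. Put $\theta(t)=\min(2/5,1/2-t)$ and $Y=X^{\theta(t)-\delta}$. By Theorem \ref{moments} and Cauchy--Schwarz, whenever $\langle1\rangle\ne0$,
\[
\langle1_{\cL\ne0}\rangle\ge\frac{|\langle\cL M\rangle|^2}{\langle|\cL M|^2\rangle}\ge\Bigl(\frac{\theta(t)}{1+\theta(t)}-O(\delta)\Bigr)\langle1\rangle.
\]
The case $B=1/2$ is the family $\sF'$, and letting $\delta\to0$ gives the proportion $2/7$.

For $\sF$, we sum over $B$ using \eqref{size}. Interchanging $a$ and $b$ conjugates the character and its central value. Since $\N a>2X^{1/2-2\delta}\ge\N b$ for every pair counted, this doubles the count. Letting $X\to\infty$ and then $\delta\to0$, we find that the lower limit is at least
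\[
2\int_0^{1/2}\frac{\theta(t)}{1+\theta(t)}\,dt=2\Bigl(\frac1{10}\cdot\frac27+\frac25-\log\frac75\Bigr)=\frac67-2\log\frac75.
\]
This proves Theorem \ref{main}.

\end{document}
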